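\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\Cal{\mathcal}
\def\eb{\varepsilon}
\def\Ree{\operatorname{Re}}
\def\Imm{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\def\dev{\operatorname{dev}}
\def\sech{\operatorname{sech}}
\def\sgn{\operatorname{sgn}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Inertial manifolds and 2D Navier--Stokes equations]
{Non-existence of normally hyperbolic inertial manifolds for 2D Navier--Stokes equations with periodic boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
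\begin{abstract}
We construct a time-independent, real analytic, unidirectional force for which the 2D Navier--Stokes equations on the flat square torus have no normally hyperbolic inertial manifold of any dimension. The obstruction lies on the global attractor, so it cannot be removed by a cut-off procedure. The proof compares the eigenvalue counting functions of two equilibria, in every symmetry sector and at every spectral level.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{s0}
The long-time behaviour of a two-dimensional viscous fluid is finite-dimensional in several senses. It is determined by finitely many Fourier modes \cite{FP67}, and it takes place on a global attractor of finite fractal dimension \cite{BV92,T97}. These facts do not provide a smooth system of ODEs for the limit dynamics. Inertial manifolds (IMs) were introduced in \cite{FST88} for this purpose. In the form used in \cite{KSZ,Z22}, an IM is a finite-dimensional invariant manifold which contains the attractor and is normally hyperbolic: perturbations transversal to it decay, and do so faster than the tangent ones. Normal hyperbolicity is what gives the manifold its exponential tracking property, its smoothness and its robustness, see \cite{RT96,Z14}.

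The classical construction needs large gaps in the spectrum of the linear part. Several methods go beyond this condition. Spatial averaging \cite{MPS88} works for scalar reaction-diffusion and Cahn--Hilliard equations on the 3D torus, see also \cite{KZ15}. Kostianko, Sun and Zelik \cite{KSZ} combined it with temporal averaging, and with cones depending on the point of the phase space, to treat the 3D complex Ginzburg--Landau equation. In one space dimension, advective terms can be handled by changes of variables \cite{KZ18} or by counting zeros \cite{Kuk26}. IMs also exist for regularized Navier--Stokes equations \cite{GG18,Guo24,K18}. For the true 2D Navier--Stokes equations, which motivated the theory, the construction proposed in \cite{Kwak} turned out to be erroneous (see \cite{KZ22}), and the existence or non-existence of an IM is listed in \cite{Z22} among the main open problems of the field.

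Negative results are known for other equations. Mallet-Paret, Sell and Shao \cite{MPSS93} and Romanov \cite{Rom00,Rom16} found reaction-diffusion equations without normally hyperbolic IMs by comparing the spectra at different equilibria. Stronger counterexamples are given in \cite{EKZ13,KZ18}. In these works the nonlinearity can be chosen to suit the argument. For the Navier--Stokes equations it is fixed, and only the force is at our disposal.

In this paper we consider the problem
\begin{equation}\label{0.ns}
\partial_tu+(u,\nabla)u+\nabla p=\nu\Delta u+g,\qquad \operatorname{div}u=0,\qquad \int u\,dx\,dy=0
\end{equation}
on the torus $(\R/2\pi\Z)^2$. Our main result is as follows.

\begin{theorem}\label{Th0}
For every $\nu>0$ there is a real analytic $2\pi$-periodic function $g_1$ with zero mean such that problem \eqref{0.ns} with $g=(g_1(y),0)$ has no normally hyperbolic IM of any dimension. Moreover, its global attractor carries no dominated stable bundle of finite codimension (see Definition \ref{Def1}).
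\end{theorem}

The second statement involves only the equation of variations along the attractor. It therefore applies to every modification of \eqref{0.ns} outside a neighbourhood of the attractor. In particular, no choice of invariant cones, fixed or floating, can produce a normally hyperbolic IM for all steady forces. We do not exclude invariant manifolds which are not normally hyperbolic, nor bi-Lipschitz Man\'e projections.

Let us describe the proof. We rescale the torus to have side $2\pi L$ with a large integer $L$, and choose a force with two special equilibria. The first is a laminar flow $P$: a jet surrounded by a weak Couette flow which fills the whole torus. The second is a stationary wave $Q$, $2\pi$-periodic in $x$, whose Reynolds stress cancels the Couette part, so that $Q$ is concentrated near the jet. Both linearizations split into $L$ symmetry sectors. Refining the idea of \cite{MPSS93,Rom00}, we observe that a normally hyperbolic IM forces the numbers of slow eigenvalues at $P$ and at $Q$ to agree in \emph{each} sector.

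We then count the eigenvalues with $\Ree z<\lambda$. For $P$, their number differs from that of the Laplacian by at least $cL\lambda^{1/4}$, with both signs occurring as the sector varies. This is due to the Y-shaped spectrum of the Couette flow, familiar from the work of Shkalikov \cite{Shk}. For $Q$, the difference is only $O(L^{0.999}\lambda^{1/4})$ in most sectors, and a contradiction follows. Small values of $\lambda$ are excluded with the help of a third solution, a travelling wave.

The estimate for $Q$ is the main difficulty. The operator is not self-adjoint, its variables do not separate, and its resolvent may be exponentially large. The bound must hold for all $\lambda$ with $L$ fixed, so even a factor $\log\lambda$ cannot be lost. We use an analytic normal form, related to the gauge transform for periodic operators \cite{PS10}, and perturbation determinants in the spirit of Markus and Matsaev \cite{MM82}. These are combined with an excision argument in Fourier space and with the fact that our jet flows in one direction only.

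The paper is organized as follows. Section \ref{s1} contains the reduction to eigenvalue counting and the tools used for it. The force and the three solutions are constructed in Section \ref{s2}. The spectrum of the laminar flow is studied in Section \ref{s3}, and that of the stationary wave in Sections \ref{s4} and \ref{s5}. Theorem \ref{Th0} is proved in Section \ref{s6}.

\section{Notations and preliminaries}\label{s1}
From now on $\nu=1$, the torus is $(\R/2\pi L\Z)^2$ with $L\in\mathbb N$, and $g=(g_1(y),0)$. The scaling $u\mapsto\nu Lu(Lx,Ly,\nu L^2t)$ brings us back to \eqref{0.ns}. We denote by $H$ the space of solenoidal $L^2$ fields with zero mean, by $S(t)$ the solution semigroup, by $S'(t,u)$ its derivative and by $\Cal A$ the global attractor.

We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $L$, of the spectral level and of the sector. We write $a\lessapprox b$ if $a\lesssim L^\epsilon b$ for every $\epsilon>0$. The integer $L$ is always large.

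\subsection{Dominated bundles and symmetry}
\begin{definition}\label{Def1}
A \emph{dominated stable bundle} is a family of closed subspaces $\Cal N_u\subset H$, $u\in\Cal A$, of finite codimension, whose orthoprojectors are norm continuous in $u$, with the following properties. First, $S'(t,u)\Cal N_u\subset\Cal N_{S(t)u}$. Second, the least singular value $m_u(t)$ of the induced map $H/\Cal N_u\to H/\Cal N_{S(t)u}$ is positive and
$$
\|S'(t,u)|_{\Cal N_u}\|\le C_ue^{-\gamma_ut}\min\{1,m_u(t)\},\qquad t\ge0,
$$
for some $C_u,\gamma_u>0$.
\end{definition}

A normally hyperbolic IM is a finite-dimensional invariant $C^1$ manifold $\Cal M\supset\Cal A$ whose tangent bundle has a continuous invariant complement, contracted exponentially and exponentially faster than the tangent vectors. The rates may depend on the point, see \cite{MPSS93,Rom16}. Over $\Cal A$ this complement is a dominated stable bundle, so it suffices to prove the second statement of Theorem \ref{Th0}.

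We write linearized equations as $\partial_tv+\Cal Lv=0$, so unstable eigenvalues have $\Ree z<0$. Eigenvalues are counted with algebraic multiplicity. For a finite group $G$ of translations in $x$, let $\Cal A^G\subset\Cal A$ be the global attractor of $S(t)$ in the subspace of $G$-invariant fields.

\begin{lemma}\label{Lem1.sym}
Let $\Cal N$ be a dominated stable bundle and let $\chi$ be a character of $G$. Then the multiplicity $n_\chi$ of $\chi$ in the complexification of $H/\Cal N_u$ is independent of $u\in\Cal A^G$. If $u\in\Cal A^G$ is an equilibrium, then $n_\chi$ is the number of eigenvalues of $\Cal L$ in the sector $\chi$ with $\Ree z<\lambda(u)$, where $\lambda(u)>0$ is independent of $G$ and $\chi$. If $u\in\Cal A^G$ is a wave travelling in $x$, then $n_\chi$ is at least the number of unstable eigenvalues in the sector $\chi$ in the moving frame.
\end{lemma}
\begin{proof}
Suppose that two dominated stable bundles $\Cal N,\Cal N'$ of equal codimension differ at $u$. A vector of $\Cal N_u'\setminus\Cal N_u$ gives $m_u(t)\le Ce^{-\gamma t}m'_u(t)$, and a vector of $\Cal N_u\setminus\Cal N'_u$ gives the same with $m$ and $m'$ interchanged. This is impossible, so the bundle is unique and hence equivariant under translations in $x$. Thus $H/\Cal N_u$ is a continuous family of representations of $G$ over $\Cal A^G$. This set is connected \cite{T97}, so the multiplicities are constant. At an equilibrium, the estimate of Definition \ref{Def1} separates the spectrum on the quotient from the spectrum on $\Cal N_u$ by a line $\Ree z=\lambda(u)>0$. At a travelling wave, $\Cal N_u$ is invariant and contracted in the moving frame, so all unstable eigenvalues belong to the quotient.
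\end{proof}

Let $u$ be an equilibrium which is $2\pi$-periodic in $x$, with Fourier coefficients $\hat u_l$, $l\in\Gamma:=\Z\times L^{-1}\Z$. The sectors of the translation by $2\pi$ are labelled by $\theta\in L^{-1}\Z/\Z$ and consist of the frequencies $\Lambda_\theta:=(\theta,0)+\Gamma$. In terms of vorticity, $\Cal L$ acts on $\ell^2(\Lambda_\theta)$ by the matrix
\begin{equation}\label{1.L}
\Cal L(\eta+l,\eta)=|\eta|^2\delta_{l,0}+i(\hat u_l\cdot\eta)\left(1-|l|^2/|\eta|^2\right).
\end{equation}
We denote by $N_\theta(u,\lambda)$ the number of its eigenvalues with $\Ree z<\lambda$, and put
$$
R:=\sqrt\lambda,\qquad Z:=R/L,\qquad e(\xi):=|\xi|^2-\lambda .
$$

\subsection{Lattice points}
Counting separately for each value of $\xi_1$, we have
\begin{equation}\label{1.triv}
\#\{\xi\in\Lambda_\theta:\ |e(\xi)-x|\le T\}\lesssim LT+L\sqrt T+\sqrt{1+\lambda+|x|+T}.
\end{equation}
We also use the theorem of Branton and Sargos \cite{BS94}, see also \cite{Bor19}: if $|h''|\asymp\lambda_2$ on an interval of length $N$, then the number of integer points within vertical distance $\delta$ of the graph of $h$ is $\lesssim N\lambda_2^{1/3}+N\delta+(\delta/\lambda_2)^{1/2}+1$. (For $\delta>1/4$ and $N\ge1$ this is trivial.)

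\begin{lemma}\label{Lem1.lat}
Let $R$ be large, $|x|\le R^2/2$, $1\le T\le R$ and $\ell\ge1$. The number of $\xi\in\Lambda_\theta$ which lie in an angle of opening $\ell/R$ and satisfy $|e(\xi)-x|\le T$ is
$$
\lesssim\ell T/Z+\ell Z^{-1/3}+L\sqrt T .
$$
If $R\ge L$, $\ell\ge L^{0.01}$ and the angular distance to the $\xi_1$-axis is $\gtrsim L^{-0.01}$, then $L\sqrt T$ may be replaced by $\sqrt T$.
\end{lemma}
\begin{proof}
Within angle $\pi/4$ of the $\xi_1$-axis, regard $\xi_1-\theta$ as a function of the integer $L\xi_2$. Then $N\lesssim L\ell$, $\lambda_2=1/(RL^2)$ and $\delta\lesssim T/R$. At angular distance $\asymp\vartheta$ from this axis, regard $L\xi_2$ as a function of the integer $\xi_1-\theta$. Then $N\lesssim\ell\vartheta$, $\lambda_2=1/(Z\vartheta^3)$ and $\delta\lesssim T/(Z\vartheta)$. We use the second description with $\vartheta\asymp1$ for the first statement, and for dyadic $\vartheta\gtrsim L^{-0.01}$ for the second.
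\end{proof}

Bands with $T>R$ are always cut into bands of width $R$. For $X\subset\Lambda_\theta$ let
$$
\nu_X(t):=\sum_{\xi\in X}\frac{t^2}{e(\xi)^2+t^2},\qquad \mathbb A:=\{\xi\in\Lambda_\theta:\ |e(\xi)|\le R^{1.98}\}.
$$
Given $\lambda$, we call $\theta$ \emph{good} if $\dist(\theta,\Z)\ge\delta_0$ and, in the case $R\ge L^{2.2}$, also
\begin{equation}\label{1.good}
\nu_{\mathbb A}(R^{0.45})\le LR^{0.47}.
\end{equation}
The constant $\delta_0>0$ is fixed in Theorem \ref{Th3}. The sets $\Lambda_\theta$ partition $(L^{-1}\Z)^2$, and an integer $n$ is a sum of two squares in $O(n^\epsilon)$ ways. Hence the mean of $\nu_{\mathbb A}(R^{0.45})$ over $\theta$ is $\lesssim LR^{0.46}$, and \eqref{1.good} fails for only $o(L)$ sectors, uniformly in $\lambda$.

\subsection{Counting by determinants}
Let $X\subset\Lambda_\theta$ be finite and let $A=E+B$ be a matrix on $\ell^2(X)$, where $E=\operatorname{diag}e(\xi)$. We denote by $\dev_X(x)$ the number of eigenvalues of $A$ with $\Ree z<x$ minus the same number for $E$. Both numbers are monotone in $x$. So bounds for $\dev_X$ at one point of $[x-t,x]$ and one point of $[x,x+t]$, where $|x|\lesssim t$, give a bound at $x$ with an extra error $O(\nu_X(t))$. We refer to this as \emph{moving the line}. Put
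$$
K(z):=|E-z|^{-1/2}B|E-z|^{-1/2},\qquad D(z):={\det}_2\left(1+B(E-z)^{-1}\right),
$$
where $\det_2(1+K)=\det(1+K)e^{-\operatorname{tr}K}$. Let $[K]:=\sum_jf(s_j)$, where $s_j$ are the singular values of $K$ and $f(s):=s^2/(1+s)$. Then $[K_1+K_2]\lesssim[K_1]+[K_2]$. Weyl's inequalities (see \cite{Sim}) give
\begin{equation}\label{1.det}
\begin{gathered}
|D|\le e^{C[K]},\qquad |D|^{-1}\le\left(2+\|B(A-z)^{-1}\|\right)^{C[K]},\\
|D|\,\|(A-z)^{-1}\|\le\|(E-z)^{-1}\|\,e^{C(1+[K])}.
\end{gathered}
\end{equation}
The last bound follows from the first, applied to rank one perturbations of $K$.

We call $Y$ a \emph{ceiling} if $\|K(z)\|\le\frac12$ whenever $|\Imm z|\ge\max\{Y,|\Ree z|\}$. Given a ceiling, we define for $0<t\le Y$
\begin{gather*}
\beta(t):=1+\sup\{[K(z)]:\ |\Imm z|\ge t,\ |\Ree z|\le100Y\},\\
J_\pm(t):=\beta(t)+\min_{|z\mp4it|\le t}\log^+\frac1{|D(z)|},\qquad
I(t):=\nu_X(t)+\sum_{j\ge0,\ 2^jt\le Y}J(2^jt),
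\end{gather*}
where $J:=\max\{J_+,J_-\}$. Note that $\beta(t/q)\le q^2\beta(t)$ for $q\ge1$, and that $[K]$ does not increase when $A$ is restricted to a subset of $X$.

\begin{lemma}\label{Lem1.count}
Let $0<t,t'\le Y$. The following statements hold with absolute constants.

1. $J(Y)\lesssim\beta(Y)$ and $J_\pm(t')\lesssim\max\{t/t',t'/t\}\left(J_\pm(t)+\beta(\min\{t,t'\})\right)$.

2. $J_\mp(t)\lesssim J_\pm(t)+\nu_X(t)$.

3. $|\dev_X(x)|\lesssim I(t)$ for $|x|\le t$.

4. On nine tenths of each disc $|z\mp4it|\le t$ we have $|D|^{-1}+t\|(A-z)^{-1}\|\le e^{CJ(t)}$. For $0<\tau\le t$ and all $x\in[-t,t]$ outside a set of measure $\tau$,
$$
\sup_{\Ree z=x}\|(A-z)^{-1}\|\le t^{-1}\exp\left(CI(t)\log(2Y/\tau)\right).
$$
\end{lemma}
\begin{proof}
Where $\|K\|\le\frac12$ we have $|\log D|\lesssim[K]$, which gives the first bound. Let $t''=\min\{t,t'\}$. The function $C\beta(t'')-\log|D|$ is superharmonic and nonnegative in $\{\pm\Imm z>t'',\ |z|<100Y\}$. In this domain the harmonic measure of the disc at height $4t'$, seen from the disc at height $4t$, is $\gtrsim\min\{t/t',t'/t\}$. This proves 1.

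To cross the real axis we make an artificial gap, as in \cite{MM82}. Let $E'$ be obtained from $E$ by adding $80t$ to the entries with $|e|\le40t$; there are $O(\nu_X(t))$ of them. Let $\widetilde D$ be the determinant associated with the splitting $A=E'+(A-E')$. It is holomorphic in $|z|\le20t$, where $\log|\widetilde D|\lesssim\beta(t)+\nu_X(t)$. For $|\Imm z|\ge t$, $|\Ree z|\le20t$, the function $\log(\widetilde D/D)$ is a sum over the modified entries of terms $O(1+|K(\xi,\xi)|)$, so it is $O(\beta(t)+\nu_X(t))$.

Now recall the following consequences of Jensen's formula and Cartan's lemma \cite{Lev}. Let a function be holomorphic and bounded by $e^b$, $b\ge1$, in a fixed domain, and at least $e^{-b}$ in modulus at some point of a fixed compact subset. Then on any compact subset its argument varies by $O(b)$ along segments free of zeros, and its modulus is at least $\epsilon^{Cb}$ outside discs with sum of radii $\epsilon\le\frac12$. Applied to $\widetilde D$ in $|z|\le20t$, this gives 2. We apply it also to $D$ at each of the $O(\log(2Y/t))$ dyadic heights between $t$ and $Y$. Together with \eqref{1.det} this gives 4. It also shows that $\arg\widetilde D$ changes by $O(I(t))$ along $\Ree z=x$, and the argument principle gives 3.
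\end{proof}

The next lemma allows us to cut $X$ into overlapping parts. We denote by $A_{X'}$ the restriction of $A$ to $X'\subset X$ and by $D_{X'}$ its determinant.

\begin{lemma}[Excision]\label{Lem1.exc}
Let $X=a\cup c\cup b$ be a partition with $\dist(a,b)\ge d$. Let $\psi:=\min\{\dist(\cdot,a),d\}$ and let $\gamma d$ be large. Assume that $\#a$ and the norms of all blocks of $e^{\pm\gamma\psi}Be^{\mp\gamma\psi}$, except the $(b,b)$ block, are at most $e^{\gamma d/20}$. If the resolvents of
\begin{equation}\label{1.four}
A_{a\cup c},\qquad A_{b\cup c},\qquad e^{\pm\gamma\psi}A_ce^{\mp\gamma\psi}
\end{equation}
at a point $z$ obey the same bound, then $|D_XD_c|\asymp|D_{a\cup c}D_{b\cup c}|$ at $z$. If they do so on the whole line $\Ree z=x$, then
$$
\dev_X(x)=\dev_{a\cup c}(x)+\dev_{b\cup c}(x)-\dev_c(x).
$$
\end{lemma}
\begin{proof}
Eliminate $c$ by a Schur complement. The inverses of the diagonal blocks of the complement are blocks of the first two resolvents. Since $\psi=0$ on $a$ and $\psi=d$ on $b$, the off-diagonal blocks have norm at most $2e^{-17\gamma d/20}$. The trace factors in $\det_2$ cancel, so $D_XD_c=D_{a\cup c}D_{b\cup c}\det(1-\Theta)$, where the trace norm of $\Theta$ is at most $\frac12$. Along the line $\Theta\to0$ at infinity, so the last factor has winding number zero.
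\end{proof}

Below $\gamma$ is a fixed small constant, the blocks in question are bounded by a power of $LR$, and $d\gg\log(LR)$. By Lemma \ref{Lem1.count}, we will only have to check that $I(t)\log(2Y/\tau)\ll d$ for the matrices \eqref{1.four}.

\section{The force and three solutions}\label{s2}
For a bounded real profile $U(y)$ and $k\ne0$, let $A_k(U)$ be the linearization at $(U,0)$ on fields with stream function $\varphi(y)e^{ikx}$. Its eigenvalue problem is the Orr--Sommerfeld equation
\begin{equation}\label{2.os}
(\partial_y^2-k^2+z)\omega=ik(U\omega-U''\varphi),\qquad\omega=\varphi''-k^2\varphi .
\end{equation}
It is equivalent to the following system for $x_1=\varphi$, which contains no derivatives of $U$:
\begin{equation}\label{2.sys}
\begin{gathered}
x_1'=x_2,\qquad x_2'=x_3-ikUx_1,\qquad x_3'=x_4+2ikUx_2,\\
x_4'=(2k^2-z)x_3-k^2(k^2-z)x_1-ikU(3k^2-z)x_1 .
\end{gathered}
\end{equation}
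We first work on the line $y\in\R$, with profiles having limits at $\pm\infty$. The spectrum in $\Ree z<k^2$ is then discrete. Adding a constant $c$ to $U$ adds $ikc$ to $z$, and replacing $U$ by $nU(ny)$ replaces $(k,z)$ by $(nk,n^2z)$. The energy estimate gives
\begin{equation}\label{2.en}
\Ree A_k(U)\ge k^2-\sup|U'|,\qquad\Ree A_k(U)\ge1\ \text{ for }\ |k|\ge2\sup|U|+1 .
\end{equation}
The first bound and a partition of unity give the usual \emph{localization principle}. If several profiles are placed far apart and joined by slowly varying pieces, then for fixed $k$ the eigenvalues in $\Ree z\le k^2/2$, the spectral projectors and their derivatives with respect to local perturbations are close to those of the separate profiles. The same holds when the line is replaced by a long circle. By the second bound, only finitely many integers $k$ need attention in such arguments.

For a mode $\varphi$ put $\Cal R(\varphi):=\Imm\int\varphi'\bar\varphi\,dy$. If $w$ is the corresponding real velocity field, then $\Cal R(\varphi)$ is a nonzero multiple of the total Reynolds stress $\int\langle w_1w_2\rangle\,dy$, where $\langle\cdot\rangle$ is the mean in $x$.

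We need one more quantity. Let $A_{k_1}(U)$ have an eigenvalue $z_1=ik_1c$, $c\in\R$, with real velocity field $w$, and let $\Sigma$ be a primitive of $\langle w_1w_2\rangle$. Let $z_0$ be a simple imaginary eigenvalue of $A_{k_0}(U)$, and assume that the operators $A_k(U)$, $k\in k_0+k_1\Z$, have no other imaginary eigenvalues. Consider the linearization at $(U-c+\eb^2\Sigma,0)+\eb w$ on the wave numbers $k_0+k_1\Z$. It has an eigenvalue
\begin{equation}\label{2.kappa}
z_0-ik_0c+\varkappa\eb^2+O(\eb^3).
\end{equation}
The number $\Ree\varkappa$ does not depend on the choice of $\Sigma$, and it does not change if a second harmonic of size $\eb^2$ is added to the field.

Let $\Cal U$ be the space of functions $\sech y\cdot p(\tanh y)$, where $p$ is a real polynomial.

\begin{lemma}\label{Lem2.prof}
There are $U\in\Cal U$ with $U\gtrsim\sech y$ and integers $k_0,k_1>1$, $k_0\notin k_1\Z$, such that:

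(a) the kernel of $A_1(U)$ is spanned by a mode with $\Cal R(\varphi)\ne0$, and $A_k(U)$ is invertible for $k=2,3,\dots$;

(b) $A_{k_1}(U)$ has a simple imaginary eigenvalue $z_1$, and $A_{jk_1}(U)$, $j\ge2$, have no imaginary eigenvalues;

(c) $A_{k_0}(U)$ has a simple imaginary eigenvalue $z_0$, the operators $A_k(U)$, $k\in k_0+k_1\Z$, have no other imaginary eigenvalues, and $\Ree\varkappa<0$;

(d) there is an affine family $U_\tau\in\Cal U$, $\tau\in\R^4$, $U_0=U$, for which $\tau\mapsto(\mathsf b,\Ree z_1,\Ree z_0)$ is a local diffeomorphism at $0$. Here $\mathsf b\in\C$ is the Lyapunov--Schmidt function of the kernel in (a).
\end{lemma}
\begin{proof}
\emph{Step 1. A nonnegative profile with a stationary mode.} Consider thin jets, $U\to\sum_j2\mu_j\delta(y-y_j)$ with $\mu_j>0$. For $k=1$, $z=0$, system \eqref{2.sys} gives in the limit the jumps $-2i\mu_j\varphi$, $4i\mu_j\varphi'$ and $-6i\mu_j\varphi$ of $\varphi'$, $\varphi''$ and $\varphi'''$ at $y_j$. Here and below $\varphi'(y_j)$ is the mean of the one-sided values. Hence
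\begin{equation}\label{2.jets}
\varphi=\sum_j\big(a_j|y-y_j|+b_j(y-y_j)\big)e^{-|y-y_j|},\qquad a_j=-i\mu_j\varphi(y_j),\quad b_j=-i\mu_j\varphi'(y_j).
\end{equation}
In particular, a jet of strength $\mu$ at $s>0$ responds to the wave $ye^{-y}$ with the wave $\varrho e^{-s}(s-y)e^{y-s}$ in $y<s$, where
$$
\varrho=-i\mu\Big(s-\frac{1-s}{1+i\mu}\Big).
$$
We take three jets: of strength $1/\sigma$ at $0$, of strength $\mu$ at $s\in(\frac14,\frac12)$, and of strength $1$ at $-r$. Here $r$ is large and $\sigma,\mu=O(re^{-r})$. We set $a_0=1$ for the jet at the origin and solve the other five equations of \eqref{2.jets} by iteration. The remaining equation $\varphi(0)=i\sigma$ becomes
$$
\mathsf b:=-i\sigma+i\mu p_1(s)+\mu^2p_2(s)-\tfrac12(1+3i)r^2e^{-2r}+o(r^2e^{-2r})=0,
$$
where
$$
p_1(s)=s(1-2s)e^{-2s}>0,\qquad p_2(s)=s(1-s)e^{-2s}\big(1-(1-2s)^2e^{-2s}\big)>0 .
$$
It has a nondegenerate solution with $\mu\sim re^{-r}/\sqrt{2p_2(s)}$ and $\sigma\sim\mu p_1(s)$, both positive. For an integer $k\ge2$ the positions are multiplied by $k$, and $\mathsf b$ is replaced by $i\mu(p_1(ks)-p_1(s))+O(\mu^2)$. This is not zero because $p_1(ks)<0$.

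The mode is $\varphi=|y|e^{-|y|}+i\mu\varphi_1+\dots$, where
$$
\varphi_1=(1-s)(1-2s)e^{-2s}ye^{-|y|}-e^{-s}\big(s|y-s|+(1-s)(y-s)\big)e^{-|y-s|}.
$$
The distant jet contributes $O(r^2\mu^2)$ to $\Cal R(\varphi)$, so $\Cal R(\varphi)=2\mu\int\varphi_1'|y|e^{-|y|}\,dy+o(\mu)$. The integral is analytic in $s>0$ and behaves like $-s^4e^{-2s}/3$ as $s\to\infty$. We can therefore choose $s\in(\frac14,\frac12)$ where it is not zero.

Now fix $r$, replace the delta functions by smooth nonnegative bumps of width $\epsilon$, and adjust $(\sigma,\mu)$ analytically in $\epsilon$ to keep $\mathsf b=0$. For each $k\ge2$ the matching determinant of \eqref{2.sys} at $z=0$ is analytic in $\epsilon\in[0,\epsilon_0)$ and nonzero at $\epsilon=0$. So (a) holds for all but countably many small $\epsilon$.

\emph{Step 2. Vortex sheets.} Let $U=c\pm4\sqrt3k_*$ for $\pm y>0$, or the mirror image of this profile. This problem was solved in \cite{TG60,Dr61}. The decaying solutions are $e^{-k|y|}$ (the potential waves) and $e^{-\beta_\pm|y|}$, where $\beta_\pm^2=k^2-z+ikU(\pm0)$. Matching them by \eqref{2.sys} gives
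$$
(\beta_++k)(\beta_-+k)+(\beta_+-\beta_-)^2=0 .
$$
For $\Ree z\le0$ and $\varsigma:=(\beta_++\beta_-)/k$ this means that
$$
\varsigma(\varsigma+2)=24k_*/k,\qquad z=ikc+k^2(4-\varsigma)(\varsigma+2)/6 .
$$
So there is an imaginary eigenvalue only for $|k|=k_*$, and it is simple. For $k=k_*=1$ the mode is $\varphi=2e^{-y}-e^{-(2+i\sqrt3)y}$ for $y>0$, with $\varphi(-y)=\overline{\varphi(y)}$. Thus $\Cal R(\varphi)=\sqrt3/6\ne0$.

The mode contains the potential wave on both sides. So does the adjoint mode. Otherwise it would by symmetry be a multiple of $e^{-\beta_\pm|y|}$ on both sides, which contradicts its $C^1$ regularity. Hence the reflection coefficient of the sheet for potential waves has a simple pole with nonzero residue at the eigenvalue.

\emph{Step 3. A profile with properties (b) and (c).} On the background $U=0$ put a sheet with $k_*=1$ at the origin, followed by a slow ramp back to $0$. Its strength is always tuned so that (b) holds with $k_1=1$. At $y=\pm d$ put two sheets with $k_*=k_0\in\mathbb N+\frac13$, so that $U=8\sqrt3k_0$ for $|y|>d$. Each of them alone has the eigenvalue $z_*=4\sqrt3ik_0^2$ at $k=k_0$. Small real perturbations of $U$ near these sheets move the two eigenvalues in arbitrary complex directions, since we can vary $k_*$ and $c$.

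We choose $k_0$ so large that the middle part transmits potential waves at $(k_0,z_*)$ with nonzero coefficients. This is possible because, after scaling $k_0$ to $1$, the middle part has total variation $O(1/k_0)$, so the coefficients tend to $1$.

Let $d\to\infty$. Across each gap the potential waves decay like $e^{-k_0d}$ and the other waves like $e^{-2k_0d}$. Write $z=z_*+e^{-2k_0d}\zeta$ and perturb the outer sheets by $O(e^{-2k_0d})$. By Step 2, the matching condition converges to
$$
(\zeta-s_-)(\zeta-s_+)=b,\qquad b\ne0 .
$$
Here $b$ is the product of the two residues and the two transmission coefficients, and $s_\pm\in\C$ are at our disposal. Choose $s_-s_+=b$ with $s_-/s_+\notin\R$ and $\Ree(s_-+s_+)\ne0$. After a small adjustment, the root $\zeta=0$ gives a simple imaginary eigenvalue $z_0$, and the other root is not imaginary. By localization there are no other imaginary eigenvalues for $k\in k_0+\Z$.

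The mode and the adjoint mode of $z_0$ concentrate at the outer sheets, and their normalized pairing stays away from zero. There the wave $w$ tends to zero and $\Sigma$ tends to the constants $\Sigma(\pm\infty)$. A constant acts on a sheet as a Galilean shift. Therefore
$$
\varkappa\to ik_0\big(p_-\Sigma(-\infty)+p_+\Sigma(+\infty)\big),\qquad p_\pm:=\frac{\partial\zeta}{\partial s_\pm}=\frac{s_\mp}{s_-+s_+},
$$
and $\Ree\varkappa\to-k_0(\Sigma(+\infty)-\Sigma(-\infty))\Imm p_+$. The jump of $\Sigma$ is nonzero by Step 2, and the sign of $\Imm p_+$ is that of $\Imm(s_-/s_+)$, which we may choose. So (c) holds for large $d$. The strengths of the middle and outer sheets move $\Ree z_1$ and $\Ree z_0$ independently.

\emph{Step 4. Assembling.} Scale the profile of Step 3 by a large $n\in3\mathbb N$. Then $k_0$ and $k_1$ become integers, and all wave numbers in (b) and (c) are at least $n/3$ in modulus. By \eqref{2.en} the profile of Step 1 is stable at these wave numbers. Add to the scaled profile a constant such that it becomes positive and $z=0$ is not an eigenvalue for any integer $k\ne0$. Only finitely many constants violate the last condition. Cut the result off slowly and place it far from the profile of Step 1. Finally, approximate the sum in $L^2$, with bounded supremum, by $\sech y\cdot p(\tanh y)$ with $p>0$ on $[-1,1]$. The four perturbations which move $(\mathsf b,\Ree z_1,\Ree z_0)$ are approximated in $\Cal U$ as well. We use them to restore $\mathsf b=\Ree z_1=\Ree z_0=0$. All other conditions are open and persist by localization.
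\end{proof}

We now pass to the torus. Let $\Diamond:=\{y\in\C:|\Imm y|\le2\min\{\Ree y,2\pi L-\Ree y\}\}$.

\begin{proposition}\label{Prop2}
Let $\eb>0$ be small and $L\ge L_0(\eb)$. There are numbers $a,\lambda_0$ with $|a|\asymp\lambda_0\asymp\eb^2$ and an analytic $2\pi L$-periodic profile $P$ with zero mean such that the following holds for $g=(-P'',0)$.

1. The equilibrium $(P,0)$ is holomorphic near $\Diamond$. There $P=a(1-y/(\pi L))+c_L+P_1$, where $c_L=O(1/L)$ is a constant, and $P_1,P_1',P_1''$ are $O(e^{-\dist(y,\{0,2\pi L\})/3})$.

2. There is an equilibrium $Q$ which is $2\pi$-periodic in $x$ and satisfies
\begin{equation}\label{2.Q}
|\hat Q_l|\le CL^{-1}e^{-\rho_0|l|},\qquad \hat Q_0=0,\qquad\langle Q_1\rangle(y)\ge-C/L,
\end{equation}
with $C,\rho_0>0$ independent of $L$.

3. There is a travelling wave $Q'$ which is $2\pi/k_1$-periodic in $x$. On the wave numbers $k_0+k_1\Z$, it has more eigenvalues with $\Ree z<0$ than $P$ has with $\Ree z<\lambda_0$.
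\end{proposition}
\begin{proof}
Define $P$ by the zero mean condition and
$$
P'=\sum_{n\in\Z}\left(U_\tau'+a\sech^2\right)(y-2\pi Ln)-\frac a{\pi L}.
$$
Then 1 holds. Consider a field $(\bar u(y),0)+v$ with $\langle v\rangle=0$ and $\int\bar u=0$. It is a solution travelling with speed $c$ if
\begin{equation}\label{2.mean}
\bar u'=P'+\langle v_1v_2\rangle-\frac1{2\pi L}\int\langle v_1v_2\rangle\,dy
\end{equation}
and if $v$ solves the equations for the wave numbers $k\ne0$. These have the linear parts $A_k(\bar u-c)$ and a quadratic nonlinearity.

We look for $Q$ with $c=0$ and $v=\eb w$, and for $Q'$ with unknown $c$ and $v=\eb w'$. The fields $w,w'\in H^1$ of the respective periodicity cells are normalized by fixing their complex components along the modes in (a) and (b). We divide the equations by $\eb$ and add two more:
$$
a=-\frac{\eb^2}2\int\langle w_1w_2\rangle\,dy,\qquad\Ree z_0(P)=\lambda_0:=\frac{\eb^2}2|\Ree\varkappa| .
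$$
The unknowns are $w,w',c,a,\tau$. The modes of Lemma \ref{Lem2.prof} solve this system up to an error which tends to zero with $\eb$ and $1/L$. By (a), (b), (d) and localization, the linearized system has a uniformly bounded inverse. The implicit function theorem gives a solution, and $|a|\asymp\eb^2$ because $\Cal R(\varphi)\ne0$.

By \eqref{2.mean} and \eqref{2.kappa}, the eigenvalue of $Q'$ corresponding to $z_0$ has real part $\lambda_0+\eb^2\Ree\varkappa+o(\eb^2)<0$. The other eigenvalues on $k_0+k_1\Z$ stay away from the imaginary axis. This proves 3.

For $Q$, the choice of $a$ cancels the two constant terms on the right-hand side of \eqref{2.mean}. The energy estimate with the weight $e^{|y|}$, which uses $k^2\ge1$, gives $|v|\lesssim\eb e^{-|y|/2}$ for $|y|\le\pi L$. Hence $\langle Q_1\rangle$ is the periodization of $U_\tau$, plus a constant $O(1/L)$, plus $O(\eb^2e^{-|y|})$. Since $U_\tau\gtrsim\sech y$, the last bound of \eqref{2.Q} follows. By local analytic regularity for elliptic systems, $Q$ is uniformly bounded in a complex strip of fixed width. By interpolation, $Q$ minus the above constant decays exponentially in a narrower strip. This gives the first bound.
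\end{proof}

We fix $\eb$ so small that $|a|\ll\sqrt{\lambda_0}\ll1$. From now on constants may depend on $\eb$, and always $\lambda\ge\lambda_0$.

\section{The spectrum of the laminar flow}\label{s3}
The linearization at $P$ in the sector $\theta$ is the direct sum of $A_k(P)$, $k\in\theta+\Z$, on the circle $\R/2\pi L\Z$. Let $n_k(\lambda)$ and $n_k^0(\lambda)$ count the eigenvalues of $A_k(P)$ and $A_k(0)$ with $\Ree z<\lambda$. They depend only on $|k|$, so we take $k\ge\delta_0$. In terms of vorticity, $\|A_k(P)-A_k(0)\|\lesssim k$.

\begin{lemma}\label{Lem3.far}
There is $C$ such that, if $m^2:=\lambda-k^2\ge Ck$, then
$$
|n_k(\lambda)-n_k^0(\lambda)|\le\#\{n\in\Z:\ |k^2+n^2/L^2-\lambda|\le C(1+k^2/m^2)\}.
$$
\end{lemma}
\begin{proof}
Consider $A_k(\sigma P)$, $0\le\sigma\le1$, and $z$ with $|\Imm z|\lesssim k$, $\Ree z-k^2\asymp m^2$. Put $p:=(z-k^2-ik\sigma P)^{1/2}$. Since $P$ has zero mean,
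$$
\Phi(z):=\int_0^{2\pi L}p\,dy=2\pi L\sqrt{z-k^2}+O(Lk^2/m^3).
$$
The function $p$ is nearly constant in $\Diamond$. So the segment $[0,\Phi]$ is the image under $s=\int_0^yp$ of a contour in $\Diamond$ with small slope. On this contour a periodic solution of \eqref{2.os} satisfies $|\varphi|\lesssim k^{-2}\sup|\omega|$. Hence $\Omega=p^{1/2}\omega$ is a periodic solution of $\Omega_{ss}+\Omega=h$ with $\int|h|\,|ds|\lesssim m^{-1}\sup|\Omega|$. The periodic Green function of $\partial_s^2+1$ on $[0,\Phi]$ is bounded by $C/\min\{1,\dist(\Phi,2\pi\Z)\}$. Thus every eigenvalue satisfies $\dist(\Phi(z),2\pi\Z)\lesssim1/m$. In particular, no eigenvalue meets the curves $\Ree\Phi\in\pi+2\pi\Z$ as $\sigma$ varies. So the numbers of eigenvalues to the left of these curves are independent of $\sigma$, and the lemma follows.
\end{proof}

Let $G(E):=0$ for $E\le0$, $G(E):=\frac23(2E)^{3/2}$ for $0\le E\le1/\sqrt3$, and
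$$
G(E):=\frac12\int_{-1}^1\Ree\sqrt{E-is}\,ds,\qquad E\ge1/\sqrt3 .
$$

\begin{lemma}\label{Lem3.near}
For every $C_*$, uniformly in $k\ge\delta_0$ and $|\lambda-k^2|\le C_*k$,
$$
n_k(\lambda)=2L\sqrt{k|a|}\,\big(G(E)+o(1)\big),\qquad E:=\frac{\lambda-k^2}{k|a|},\qquad L\to\infty .
$$
\end{lemma}
\begin{proof}
Write $z=k^2+k|a|\zeta$ and $N:=2\pi L\sqrt{k|a|}$. Let $\mathbb M$ be the monodromy matrix of \eqref{2.os} and
$$
u_L(\zeta):=N^{-1}\log\left|e^{-2\pi Lk}\det(\mathbb M-1)\right| .
$$
Let $h_\pm:=\frac13\Ree(\zeta\pm i)^{3/2}$, with a branch continuous on $[\zeta-i,\zeta+i]$. Put $u_*:=|h_+|+|h_-|$ in the triangle with vertices $\pm i$, $1/\sqrt3$, and $u_*:=|h_+-h_-|$ outside it. This function is continuous, and harmonic off the graph
$$
\Cal Y:=[i,1/\sqrt3]\cup[-i,1/\sqrt3]\cup[1/\sqrt3,\infty).
$$
We claim that $u_L\to u_*$ in $L^1_{loc}(\C)$.

\emph{Upper bound.} We may compute $\mathbb M$ along any contour in $\Diamond$ from $0$ to $2\pi L$ with slope at most $\sqrt3$. Use the variables $L^{-1/2}(k\varphi,\varphi')$ and $(\omega,\omega'/\sqrt k)$. The coupling between the two pairs has integral $O(L^{1/2})=o(N)$. The first pair grows at most like $e^{2\pi Lk}$. For the second pair we freeze the coefficients on a fine partition of the contour; the term $P_1$ contributes only $O(\sqrt k)$ to the exponent. The growth is at most $\exp(\int|\Imm(p\,dy)|+o(N))$, where $p^2=k|a|w$ and $w$ is the affine function of $y$ which takes the values $\zeta\pm i$ at the two ends. The same estimates apply to the exterior powers of $\mathbb M$. Hence $u_L$ is locally bounded above, and $\limsup u_L(\zeta)$ does not exceed the variation of $\frac13\Ree w^{3/2}$ along the contour.

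For $\Ree\zeta\le0$ we take the real contour. For $\Ree\zeta>0$ we distinguish two cases. If the points $\zeta\pm i$ are seen from $0$ under an angle of at least $2\pi/3$, we take the broken line through $w=0$. Otherwise we take the preimage of a straight segment under $w\mapsto w^{3/2}$. In all cases the slope is at most $\sqrt3$ and the variation equals $u_*(\zeta)$.

\emph{Lower bound.} By Hadamard's factorization, the ratio of $\det(\mathbb M-1)$ to the same function for $P=0$ is the Fredholm determinant of $1+(A_k(P)-A_k(0))(A_k(0)-z)^{-1}$. For large negative $\zeta$ this perturbation of the identity has small norm, zero trace, and squared Hilbert--Schmidt norm $O(N|\zeta|^{-3/2})$. Thus $u_L=|\zeta|^{1/2}+O(|\zeta|^{-3/2})+o(1)$ there, and $u_*$ has the same expansion.

It follows that the subharmonic functions $u_L$ are precompact in $L^1_{loc}$. For any limit $u$, the difference $u_*-u$ is nonnegative and superharmonic in the connected set $\C\setminus\Cal Y$, and it is $O(|\zeta|^{-3/2})$ on the negative axis. A positive superharmonic function in this slit domain is $\gtrsim|\zeta|^{-1/2}$ on the far negative axis. So $u=u_*$.

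The eigenvalue counting measures, divided by $N$, therefore converge to $\frac1{2\pi}\Delta u_*$. This measure does not charge vertical lines, and it gives the mass $G(E)/\pi$ to the half-plane $\Ree\zeta<E$. The eigenvalues in this half-plane lie in a fixed compact set, which finishes the proof.
\end{proof}

\begin{theorem}\label{Th3}
There are $\delta_0,c>0$ such that, for all large $L$ and every $\lambda\ge\lambda_0$, there are good sectors $\theta_\pm$ with
$$
\pm\big(N_{\theta_\pm}(P,\lambda)-N_{\theta_\pm}(0,\lambda)\big)\ge cLR^{1/2}.
$$
\end{theorem}
\begin{proof}
Let $G_0(E):=G(E)-\sqrt{E_+}$. From the explicit formulas, $G_0\le-\frac14$ on $[0.16,0.17]$, $G_0\le G_0(1/\sqrt3)<0.07$ everywhere, and $0<G_0(E)\asymp E^{-3/2}$ for $E\ge1/\sqrt3$. Consider
$$
\Psi(\theta):=\sum_{k\in\theta+\Z}\sqrt{|k|}\,G_0(E_k),\qquad E_k:=\frac{\lambda-k^2}{|ka|},
$$
and note that $E_k\ge2(R-|k|)/|a|$ for $|k|\le R$.

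Suppose that $E_k\in[0.16,0.17]$ for some $k\in\theta+\Z$. Then $|k|/R$ is close to $1$, since $|a|\ll R$. At most one other $k$ has $0\le R-|k|<1$, and the remaining terms add up to $O(|a|^{3/2}R^{1/2})$. Hence $\Psi(\theta)\le-0.1R^{1/2}$.

Suppose instead that some $k\in\theta+\Z$ has $r/4\le R-|k|\le r/2$, where $r=\min\{R,1\}$, and that none has $0\le R-|k|\le|a|$. Then all terms are nonnegative, and $\Psi(\theta)\gtrsim R^{1/2}$.

Each of these two conditions holds on an interval of $\theta\in\R/\Z$ whose length is bounded below independently of $\lambda$ and $L$. We fix $\delta_0$ much smaller than this length. Then both intervals contain good sectors.

It remains to compare $\sum_k(n_k-n_k^0)$ with $2L|a|^{1/2}\Psi(\theta)$ for good $\theta$. Let $C_*$ be large. The wave numbers with $k^2-\lambda>C_*|k|$ contribute nothing. There are boundedly many with $|\lambda-k^2|\le C_*|k|$, and by Lemma \ref{Lem3.near} they give an error $o(L)R^{1/2}$. Those with $\lambda-k^2>C_*|k|$ exist only if $R^2\ge C_*\delta_0$, and their part of $\Psi/R^{1/2}$ tends to zero as $C_*\to\infty$. By Lemma \ref{Lem3.far}, their part of the sum is bounded by the number of $\xi\in\Lambda_\theta$ with
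$$
|\xi_2|\asymp\ell\gtrsim\min\{R,\sqrt{C_*R}\},\qquad|e(\xi)|\lesssim R^2/\ell^2 .
$$
For each dyadic $\ell$, Lemma \ref{Lem1.lat} bounds this number by $C(LR/\ell+\ell Z^{-1/3})$. The first terms add up to $O(C_*^{-1/4}LR^{1/2})$. The second terms add up to $o(L)R^{1/2}$ if $R\le L^{2.2}$ or if we keep only $\ell\le R^{0.78}$. In the remaining case $|e(\xi)|\le R^{0.45}$, and we use \eqref{1.good}. It suffices to choose first $C_*$ and then $L$ large.
\end{proof}

\section{A normal form at the stationary wave}\label{s4}
The advective term in \eqref{1.L} has size $R$ near the circle $|\xi|=R$. In this section we remove it, except near the resonant lines $\xi\cdot l=0$. We call $l\in\Gamma\setminus\{0\}$ \emph{horizontal} if $l_1=0$ and \emph{oblique} otherwise. Throughout the section $R\ge L^{0.65}$, $\dist(\theta,\Z)\ge\delta_0$ and
\begin{gather*}
M_0:=L^{0.3}R^{1/2}\le R^{0.97},\qquad M:=L^{0.06}(1+Z)^{1/2},\qquad W_0:=Z+RM_0^{-1}\log R,\\
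m(\xi):=M_0+\min\{|\xi_2|,R^{0.99}\},\qquad\chi(s):=e^{-s^2},\qquad\kappa(\xi):=\exp\big(-(e(\xi)/R^{1.99})^{100}\big),\\
w_h:=R^2m^{-2}\log L,\qquad w_\infty:=1+(R+|\xi|)\min\{1,|e|/R^{1.99}\}^{100}.
\end{gather*}
The numbers $M_0$ and $M$ are the widths of the horizontal and oblique resonance zones. Note that $w_\infty\lesssim1$ on $\mathbb A$. For $s\ge1$ and a large constant $C_0$, let
$$
O_s:=\{\xi:\ |\xi\cdot l|\le sM|l|\ \text{ for some oblique $l$ with }|l|\le C_0\log s\}.
$$
In particular, $O_1=\varnothing$. We say that a matrix $B$ has \emph{order} $w$ if
$$
\sum_le^{\rho|l|}\big(|B(\xi+l,\xi)|+|B(\xi,\xi+l)|\big)\lesssim w(\xi)
$$
for some fixed $\rho>0$. We say that it is \emph{localized of order} $w$ if each term of this sum is $\lesssim w(\xi)/L$; this implies order $w$. All weights satisfy $w(\xi+l)\lesssim(1+|l|)^Cw(\xi)$.

\begin{proposition}\label{Prop4}
The operator $\Cal L-\lambda$ at $Q$ is similar on $\ell^2(\Lambda_\theta)$ to $E+F+B_h+B_\infty+V$, where
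$$
F=i\sgn(\xi_1)\,\varpi\,\big(\langle Q_1\rangle+C/L\big)\,\varpi,\qquad\varpi(\xi)^2:=|\xi_1|\kappa(\xi)\chi(\xi_2/M_0),
$$
and the middle factor is multiplication by a nonnegative function of $y$. The matrix $B_h$ is self-adjoint and localized of order $w_h$, the matrix $B_\infty$ is localized of order $w_\infty$, and $V$ has an order $W$ such that, for every $s\ge1$,
\begin{equation}\label{4.W}
W\lesssim R^{0.03}+W_0(M_0/m)^2+L^{-0.05}w_\infty+(Z+M)s^{-2}\quad\text{outside }O_s .
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1. Commutators.} Let $b_l(\eta):=B(\eta+l,\eta)$ be the symbol of $B$, and let $\phi_l$ be the symbol of $\Phi$. The symbol of $[\Phi,B]$ is
\begin{equation}\label{4.com}
\sum_{l'+l''=l}\Big[\big(\phi_{l'}(\eta+l'')-\phi_{l'}(\eta)\big)b_{l''}(\eta)-\big(b_{l''}(\eta+l')-b_{l''}(\eta)\big)\phi_{l'}(\eta)\Big].
\end{equation}
Suppose that the symbols are holomorphic in a tube $|\Imm\eta|\lesssim\mu$ and that their orders $w,w'$ vary on the scale $\mu$. By Cauchy's estimate, the commutator has order $ww'/\mu$ in a smaller tube. More precisely, let
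$$
\|B\|_\sigma:=\sup_{|\Imm\eta|<\sigma\mu}w(\Ree\eta)^{-1}\sum_le^{\sigma\rho|l|}|b_l(\eta)|,
$$
and let $\|\Phi\|$ be this norm with $\sigma=2$ and $w=1$. Then \eqref{4.com} gives $\|[\Phi,B]\|_{\sigma-\delta}\lesssim(\delta\mu)^{-1}\|\Phi\|\|B\|_\sigma$ for $\frac12\le\sigma-\delta<\sigma\le1$. For commutators of length $n$ we take $\delta=1/(2n)$; the resulting factor $n^n$ is compensated by the factorial in the exponential series. Thus, for $\Cal T=\prod_je^{\Phi_j}$,
\begin{equation}\label{4.lie}
\|\Cal T^{-1}B\Cal T-B\|_{1/2}\lesssim\epsilon\|B\|_1,\quad\text{provided that }\ \epsilon:=\mu^{-1}\sum_j\|\Phi_j\|\ \text{ is small}.
\end{equation}
Rows are treated by transposition. The same proof works for localized orders, if the supremum over $\eta$ in $\|\Phi\|$ is placed inside the sum. We also use the identity
\begin{equation}\label{4.id}
e^{-\Phi}(E+B)e^\Phi=E+B'+\int_0^1e^{-s\Phi}[sB+(1-s)B',\Phi]e^{s\Phi}\,ds,\qquad B':=B+[E,\Phi].
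\end{equation}

Below, symbols are written in terms of the midpoint $\xi=\eta+l/2$, so that $[E,\Phi]$ has the symbol $2(\xi\cdot l)\phi_l$. Since $\hat Q_l\cdot l=0$, the advective term has the symbol $i\hat Q_l\cdot\xi$. We split it into $v_l:=i(\hat Q_l\cdot\xi)\kappa(\xi)$ and a remainder $B_\infty$. By \eqref{2.Q}, the first part is skew-adjoint and localized of order $R$ in the tube of width $R^{0.99}$. The second is localized of order $w_\infty$ in the tube of width $M_0$.

\emph{Step 2. Horizontal frequencies.} Let $\phi_l:=-v_l(1-\chi(\xi_2/M_0))/(2\xi\cdot l)$ for horizontal $l$. Conjugation by $e^\Phi$ replaces these $v_l$ by $v_l\chi(\xi_2/M_0)$, and we denote the resulting matrix by $F'$. The matrix $\Phi$ is self-adjoint, and
$$
|\phi_l|\lesssim\frac R{L|l|\,m}e^{-\rho_0|l|}.
$$
So \eqref{4.lie} holds with $\mu=M_0$ and $\epsilon\lesssim RM_0^{-2}\log L\lessapprox L^{-0.6}$.

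Let $B_h$ be the integral in \eqref{4.id} with the exponentials omitted, where $B$ has the symbol $v_l$, $l\in\Gamma$. It is the commutator of a skew-adjoint and a self-adjoint matrix, hence self-adjoint. The bounds for the symbols hold in complex neighbourhoods of radius $cm(\xi)$, and $\sum(L|l|)^{-1}e^{-\rho|l|}\lesssim\log L$ over horizontal $l$. So $B_h$ is localized of order $w_h$ by \eqref{4.com}. The rest of the integral has order $\epsilon w_h\lesssim Z(M_0/m)^2$.

\emph{Step 3. Oblique frequencies.} Let $\mu_j:=2^{-j}R^{0.99}$, $0\le j\le j_*$, where $\mu_{j_*}\asymp M$. Let $V_j$ have the symbol $v_l\chi(\xi\cdot l/(\mu_j|l|))$ for oblique $l$, and let $V_{-1}$ have the symbol $v_l$. Define $\Phi_j$ by $[E,\Phi_j]=V_j-V_{j-1}$, and conjugate successively by $e^{\Phi_0},e^{\Phi_1},\dots$. In the tube of width $\mu_j$, the matrices $V_j$ and $V_{j-1}$ have order $a_j$, and $\Phi_j$ has order $a_j/\mu_j$. Here $a_0=R$ and
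$$
a_j(\xi):=Z\Big(1+\frac{||\xi|-R|}{R^{0.99}}\Big)^{-400}\sum_{l\text{ oblique}}e^{-\rho|l|}\Big(1+\frac{|\xi\cdot l|}{\mu_j|l|}\Big)^{-4},\qquad j\ge1 .
$$
For fixed $l_1\ne0$, the directions of the vectors $l$ with $|l|\le n$ are separated by angles $\gtrsim1/(Ln^2)$. Hence $a_j\lesssim Z+\mu_j$ everywhere and, for $C_0$ large,
$$
a_j\lesssim(Z+\mu_j)\big(\min\{1,\mu_j/(sM)\}^2+s^{-2}\big)\quad\text{outside }O_s .
$$
So \eqref{4.lie} holds with $\mu=M$ and $\epsilon\lesssim(R^{0.01}+Z/M)/M\lesssim L^{-0.05}$. The last matrix $V_{j_*}$ and the errors from \eqref{4.id} have total order $a_{j_*}+\sum_j(a_j/\mu_j)^2$. Outside $O_s$ this is $\lesssim R^{0.03}+(Z+M)s^{-2}$.

We must also estimate the commutators $[F'+B_h,\Phi_j]$. If $|\xi_2|\le R^{0.99}$ and $|\xi|\asymp R$, then $|\xi\cdot l|\gtrsim R$ for all oblique $l$ with $|l|\le R^{0.005}$. So in the strip $|\xi_2|\le R^{0.99}$ every $\Phi_j$ has order $1$, and order $R^{-10}$ if $\mu_j\le M_0$. Since $F'+B_h$ has order $R(M_0/m)^2$ in the tube of width $M_0$, the commutators add up to order $W_0(M_0/m)^2$ in this strip. Outside the strip $F'+B_h$ has order $R^{0.03}$, and so does the sum of the commutators. By \eqref{4.lie}, later conjugations preserve the orders of all errors. All the conjugations together change $B_\infty$ by a matrix of order $L^{-0.05}w_\infty$.

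\emph{Step 4. The remaining terms.} In the nonlocal term of \eqref{1.L} write
$$
|\eta|^{-2}=\big(1-e^{-|\eta|^2/M_0^2}\big)|\eta|^{-2}+e^{-|\eta|^2/M_0^2}|\eta|^{-2}.
$$
The first part extends to an entire function and gives a matrix of order $1$ in the tube of width $M_0$, so \eqref{4.lie} applies. The second gives a matrix of order $1$ on $\Lambda_\theta$, since $|\eta|\ge\delta_0$. Because $\kappa\le e^{-cR}$ for $|\xi|\le R/2$, its commutators with the generators have order $\exp(-cR^2/M_0^2)$. The sum of the norms of the generators is $o(R^2/M_0^2)$, so this matrix keeps order $1$ too. Finally, $F-F'$ has order $R^{0.03}+W_0(M_0/m)^2$ by the mean value theorem. We collect all errors in $V$.
\end{proof}

\section{The spectrum of the stationary wave}\label{s5}
The aim of this section is the following counterpart of Theorem \ref{Th3}.

\begin{theorem}\label{Th5}
For all large $L$, every $\lambda\ge\lambda_0$ and every good $\theta$,
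$$
|N_\theta(Q,\lambda)-N_\theta(0,\lambda)|\lesssim L^{0.999}R^{1/2}.
$$
\end{theorem}

For $R\ge L^{0.65}$, let $A=E+B$ be the operator of Proposition \ref{Prop4}. We consider its restrictions to subsets of the ball $\mathbb B:=\{\xi\in\Lambda_\theta:|e|\le(LR)^4\}$. The matrices $B$ and $e^{\pm\gamma\psi}Be^{\mp\gamma\psi}$ have order
$$
W^+:=W+w_h+w_\infty+R(1+|\xi_2|/M_0)^{-100}.
$$
By Schur's test, a matrix of order $w$ has the form $w^{1/2}B_0w^{1/2}$ with $B_0$ bounded. Hence $\|K(z)\|\lesssim\sup_XW^+/|e-z|$, and $CR$ is always a ceiling. Moreover:

(i) a term of order $w$ contributes $\lesssim\sum_Xf(w/|e-z|)$ to $[K]$;

(ii) a localized term of order $w$ contributes $\lesssim L^{-1}\sum_Xw^2/|e-z|^2$, by the Hilbert--Schmidt bound;

(iii) $F$ contributes $\lesssim L^{-1}\sum_{|e|\le LR}\varpi^2/|e-z|+\sum_{|e|>LR}\varpi^4/e^2$.

\noindent To see (iii), write the contribution of $F$ to $K$ as $i\Theta\sgn(\xi_1)\Theta^*$, where $\Theta=|E-z|^{-1/2}\varpi(\langle Q_1\rangle+C/L)^{1/2}$. We estimate the rows with $|e|\le LR$ in the Hilbert--Schmidt norm, using that $\langle Q_1\rangle$ has zero mean, and the other rows in the Schatten $4$-norm.

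Let $t=\delta R\ge\max\{1,Z^{2/3}\}$ with $\delta\ge L^{-2}$, and put $h:=M_0+R^{1/2}\delta^{-1/2}$ and $\alpha:=W_0/R$. Summing dyadically in $|e-\Ree z|$ and $|\xi_2|$ with the help of Lemma \ref{Lem1.lat}, we obtain
\begin{equation}\label{5.beta}
\beta(t)\lessapprox h\left(1+L^{-1.2}/\delta+L\alpha\min\{1,\alpha/\delta\}\right)+L^{0.9}R^{0.02}+\beta_{ob}(t).
\end{equation}
The three terms in the bracket come from $F$, from $B_h$ and from the second term of \eqref{4.W}. The next term accounts for all points outside $\mathbb A$. Finally, $\beta_{ob}$ is the contribution on $\mathbb A$ of the first and last terms of \eqref{4.W}.

Assume now that $R\ge L^{1.32}$. Then $M\le Z$ and $\alpha\lessapprox L^{-0.96}$. The set $O_s$ consists of $O(L\log^2s)$ strips. The second statement of Lemma \ref{Lem1.lat} applies to those with $|l|\lesssim L^{0.01}$, and the others occur only if $L\lesssim\log^{100}s$. So, for $s\ge2$, the number of points of $O_s\cap\mathbb A$ in a band of width $T$ is
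$$
\lesssim L(\log s)^C\big(sMT/Z+sMZ^{-1/3}+\sqrt T\big).
$$
(For $sM\ge Z$ we simply count in the whole band.) Put $t_0:=L^{-0.01}Z$. Summation over dyadic $s$ gives $\beta_{ob}(t)\lessapprox LM\min\{1,Z/t\}+L^{0.9}$ for $t\ge t_0$. Therefore
\begin{equation}\label{5.beta2}
\beta(t_0)\lessapprox L^{0.56}R^{1/2},\qquad\beta(\delta R)\lessapprox\big(L^{0.3}+\delta^{-1/2}\big)R^{1/2}\quad\text{for }\ \delta\ge L^{-0.7}.
\end{equation}
Descending from the ceiling $CR$ to the height $t_0$ by Lemma \ref{Lem1.count} would cost a factor $L^{1.01}$, which is too much. The next lemma avoids this loss by using the sign of the jet. Let $d:=L^{0.62}R^{1/2}\le R^{0.97}$ and
$$
\Pi_j:=\{\xi\in\Lambda_\theta:\ |\xi_2|\le jd,\ ||\xi_1|-R|\le jd\},\qquad j=1,2 .
$$

\begin{lemma}\label{Lem5.jet}
Let $R\ge L^{1.32}$ and $\Pi_2\subset X\subset\mathbb B$. Then, for $0<t\le Z$,
\begin{equation}\label{5.I}
I(t)\lesssim L^{0.975}R^{1/2}+L^{0.6}R^{1/2}(Z/t)^3+\nu_X(t).
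\end{equation}
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{5.J}
J(t_0)\lessapprox L^{0.61}R^{1/2}.
\end{equation}
Consider the box $\Pi_2\cap\{\xi_1>0\}$. On it $-iF\ge0$, the matrix $E+B_h$ is self-adjoint, and the other terms have norm $O(W_0)$. So the resolvent is bounded by $2/|\Imm z|$ for $\Imm z\le-CW_0$. By \eqref{1.det} and \eqref{5.beta2}, $J_-(CW_0)\lessapprox L^{0.56}R^{1/2}$. We have $W_0/t_0\lessapprox L^{0.05}$, and $\nu(t_0)\lesssim L^{0.61}R^{1/2}$ on the box by Lemma \ref{Lem1.lat}. Parts 1 and 2 of Lemma \ref{Lem1.count} now give \eqref{5.J} for this box. The other box is treated in the same way, starting from the upper half-plane.

On $X\setminus\Pi_1$ either $|\xi_2|>d$ or $|e|\gtrsim Rd$. So $CZ$ is a ceiling for this set, and $J(t_0)\lessapprox L^{0.57}R^{1/2}$ for it. The overlap $\Pi_2\setminus\Pi_1$ does not meet $O_s$ for $s=L^{0.01}$. Hence $W^+=o(t_0+|e|)$ on it, and $t_0$ is a ceiling there, also for the conjugated matrices.

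By part 4 of Lemma \ref{Lem1.count}, each disc $|z\mp4it_0|\le t_0$ contains a point where, for all these sets, the logarithms of $|D|^{-1}$ and of the resolvent norm are $\lessapprox L^{0.61}R^{1/2}$, which is $o(d)$. The coupling between the two boxes is $O(e^{-cR})$, so the same holds for $\Pi_2$. Lemma \ref{Lem1.exc} with $a=\Pi_1$ and $c=\Pi_2\setminus\Pi_1$, together with $|D_c|\le e^{C\beta(t_0)}$, gives \eqref{5.J} for $X$.

For $\delta R\ge t_0$ we apply part 1 of Lemma \ref{Lem1.count} from below if $\delta\le L^{-0.648}$, and from the ceiling otherwise. By \eqref{5.J} and \eqref{5.beta2}, the two bounds for $J(\delta R)$ are
$$
\delta L^{1.62}R^{1/2}\qquad\text{and}\qquad\delta^{-1}\big(L^{0.3}+\delta^{-1/2}\big)R^{1/2}.
$$
So $J(\delta R)\lessapprox L^{0.972}R^{1/2}$. At lower heights, $J(t_0/q)\lesssim q^3J(t_0)$ for $q\ge1$. Summation over the dyadic heights gives \eqref{5.I}.
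\end{proof}

\begin{proof}[Proof of Theorem \ref{Th5}]
The operator $A$ is a relatively compact perturbation of $E$. So, for all but countably many $x$, its number of eigenvalues with $\Ree z<x$ is that of its restrictions to sufficiently large balls. On subsets of $\{|e|\ge\frac12(LR)^4\}$, and for large $R$ on subsets of $\{|e|\ge\frac12R^{1.98}\}$, we have $\|K\|\le\frac12$ in the strip $|\Ree z|\le1$. Hence $\dev=0$ for such sets. By excision and moving the line, it is enough to bound $\dev_{\mathbb B}(x)$ for $|x|\le1$, provided that $I\le(LR)^{3/2}$ for $\mathbb B$. We may use $\mathbb A$ instead, provided that $I\lesssim R^{0.95}$ for $\mathbb A$. (If $t<1$ below, we move the line by $t$ instead of $1$.) We distinguish four ranges of $R$.

\emph{Case I: $R\le L^{0.65}$.} Here we take $A=\Cal L-\lambda$ itself. Then $B$ is localized of order $1+|\xi|$, and $CR$ is a ceiling. Let $t=L^{-0.002}R^{1/2}$. By (ii) and \eqref{1.triv}, $\beta(t)\lesssim L^{0.003}R^{3/2}$. Hence
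$$
I(t)\lesssim\beta(t)R/t+\nu_{\mathbb B}(t)\lesssim L^{0.005}R^2+L^{0.999}R^{1/2}\lesssim L^{0.999}R^{1/2},
$$
and part 3 of Lemma \ref{Lem1.count} applies.

\emph{Case II: $L^{0.65}\le R\le L^{1.32}$.} We take the same $t$. Then $h\lesssim M_0+L^{0.001}R^{3/4}$, and the bracket in \eqref{5.beta} is $\lessapprox1+L^{0.402}R^{-1/2}$. By \eqref{1.triv}, $\beta_{ob}(t)\lesssim L(Z+M+R^{0.03})^2/t$. Altogether $\beta(t)\lessapprox L^{0.991}$, and again $I(t)\lesssim L^{0.999}R^{1/2}$.

\emph{Case III: $L^{1.32}\le R\le L^{2.2}$.} We take $t=L^{-0.12}Z$. Lemmas \ref{Lem5.jet} and \ref{Lem1.lat} give $I(t)\lesssim L^{0.98}R^{1/2}$.

\emph{Case IV: $R\ge L^{2.2}$.} Now no single choice of $t$ is sufficient. We first cut the annulus into pieces and then shrink each piece onto its resonances.

\emph{Step 1. Cutting the annulus.} Lemma \ref{Lem5.jet} with $t=ZL^{0.15}R^{-1/8}$ gives $I\lesssim R^{0.95}$ for every $X$ with $\Pi_2\subset X\subset\mathbb A$. In particular, we may work on $\mathbb A$. Let $\vartheta(\xi)\in[0,\pi/2]$ be the angle between $\xi$ and the $\xi_1$-axis. Put
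$$
\mathbb A_i:=\{\xi\in\mathbb A:\ i\le L\vartheta(\xi)<i+1\},\qquad i_0:=\lceil L^{0.99}\rceil,\qquad\mathbb H:=\bigcup_{i<2i_0}\mathbb A_i .
$$
On $\mathbb A_i$ with $i\ge i_0$ we have $W^+\lesssim R^{0.03}+Zs^{-2}$ outside $O_s$, so $CZ$ is a ceiling. For $sM\le Z$, only $O(\log^3s)$ strips of $O_s$ meet $\mathbb A_i$, by the separation of directions used in Section \ref{s4}. For a union of $n$ such sets, (i) and Lemma \ref{Lem1.lat} give $\beta(Z)\lesssim nM$. Hence
\begin{equation}\label{5.ob}
I(Z/q)\lesssim q^3nM+\nu_X(Z/q),\qquad q\ge1,
\end{equation}
for every subset $X$ of this union, and also for the conjugated matrices. Since $M\lesssim Z^{0.55}$, the choice $q=Z^{0.1}$ gives $I\lesssim nZ^{0.9}\lesssim R^{0.95}$.

There are $O(L^2)$ unions of consecutive sets $\mathbb A_i$. By Lemma \ref{Lem1.count} with $\tau=L^{-3}$, each of the intervals $(-1,0)$ and $(0,1)$ contains points $x$ for which all the resolvent bounds hold at once. Fix such an $x$. We first excise with $a\cup c=\mathbb H$ and $b\cup c=\bigcup_{i\ge i_0}\mathbb A_i$. This is allowed since $\dist(a,b)\gtrsim RL^{-0.01}\gg R^{0.95}\log R$.

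Next let $d_{i,j}$ be the value of $\dev(x)$ for $\mathbb A_i\cup\dots\cup\mathbb A_j$, where $i\ge i_0$. For $j-i\ge2$ we excise with $a=\mathbb A_i$ and $b=\mathbb A_j$. The distance is $\gtrsim(j-i)Z\gg(j-i)Z^{0.9}\log R$, so
$$
d_{i,j}=d_{i,j-1}+d_{i+1,j}-d_{i+1,j-1},\quad\text{and hence}\quad d_{i,j}=\sum_{i\le p<j}d_{p,p+1}-\sum_{i<p<j}d_{p,p}.
$$
It remains to bound the sum of $|\dev_X(x)|$ over the pieces $X=\mathbb H$, $\mathbb A_i$ and $\mathbb A_i\cup\mathbb A_{i+1}$, where $i\ge i_0$.

\emph{Step 2. Shrinking a piece.} Put $M_*:=L^{0.97}R^{1/2}$ and $\ell_*:=L^{-0.01}R$ if $X=\mathbb H$. Put $M_*:=M$ and $\ell_*:=Z$ for the other pieces. For $s=2^jL^{0.01}$, $j\ge0$, let
$$
X_s:=\{\xi\in X:\ |\xi\cdot l|\le sM_*|l|\ \text{ for some $l\in\Gamma$ with }0<|l|\le C_0\log s\}.
$$
We stop at the first $s$ with $sM_*\ge\ell_*$, and for this value we set $X_s:=X$. All these $s$ are $\lesssim Z^{1/2}$. Thus $T_s:=Zs^{-1.8}\ge R^{0.03}$, and
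\begin{equation}\label{5.shell}
W^+\lesssim T_s\quad\text{on }\ X\setminus X_s .
\end{equation}
The set $X_s$ is covered by $O((\log s)^C)$ angles of opening $sM_*/R$. For $X=\mathbb H$ this holds because an oblique strip can meet $\mathbb H$ only if $|l|\gtrsim L^{0.01}$, and then $L\lesssim\log^{100}s$. By Lemma \ref{Lem1.lat},
\begin{equation}\label{5.nu}
\nu_{X_s}(T)\lesssim M_*(\log s)^C\big(sT/Z+sZ^{-1/3}+\sqrt{T/Z}\big).
\end{equation}
Together with \eqref{5.I} for $\mathbb H$ and \eqref{5.ob} for the other pieces, this gives
\begin{equation}\label{5.Is}
I(Zs^{-0.1})\lesssim s^{0.95}M_*\quad\text{for }X_s .
\end{equation}

We now excise in $X_{4s}$, with $a=X_s$ and $c=X_{2s}\setminus X_s$. The distance between $a$ and $b$ is at least $sM_*$. By \eqref{5.shell}, the sets $c$ and $b\cup c$ have the ceiling $CT_s$. So for them, and for the conjugated matrices,
$$
I(CT_s)\lesssim1+\nu_{X_{4s}}(T_s)\lesssim s^{0.95}M_* .
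$$
Take $\tau=T_s/10$. Since $s\ge L^{0.01}$, we have $\log(2Y/\tau)\lesssim\log s$, and $s^{0.95}M_*\log s\ll sM_*$. Therefore Lemma \ref{Lem1.exc} applies at some point of every interval of length $T_s$ in $|x|\le4T_s$. Put $\mathsf d_s:=\sup_{|x|\le10T_s}|\dev_{X_s}(x)|$ and note that $10T_{4s}+T_s\le10T_{2s}\le4T_s$. Moving the line, we obtain
$$
\mathsf d_{4s}\le\mathsf d_{2s}+C\big(1+\nu_{X_{4s}}(T_s)\big).
$$
For the first two values of $s$, \eqref{5.Is} gives $\mathsf d_s\lesssim L^{0.01}M_*$. By \eqref{5.nu}, the terms $\nu_{X_{4s}}(T_s)$ with $s\le Z^{0.31}$ add up to $O(M_*)$. For the other $O(\log R)$ values of $s$ we have $T_s\le R^{0.45}$. Thus
$$
|\dev_X(x)|\lesssim L^{0.01}M_*+\big(1+\nu_X(R^{0.45})\big)\log R,\qquad|x|\le1 .
$$
We sum over the pieces and use \eqref{1.good}. The result is
$$
|N_\theta(Q,\lambda)-N_\theta(0,\lambda)|\lesssim L^{0.98}R^{1/2}+L^{1.01}M+LR^{0.47}\log R\lesssim L^{0.98}R^{1/2},
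$$
and the theorem is proved.
\end{proof}

\section{Inertial manifolds}\label{s6}
We now combine the two counting theorems.

\begin{proof}[Proof of Theorem \ref{Th0}]
Let $g=(-P'',0)$ be the force of Proposition \ref{Prop2}. Fix $L$ so large that Theorems \ref{Th3} and \ref{Th5} hold and that the bound of Theorem \ref{Th5} is less than $cLR^{1/2}$, where $c$ is the constant of Theorem \ref{Th3}. This choice does not depend on $\lambda$. Suppose that $\Cal A$ carries a dominated stable bundle. Let $\lambda:=\lambda(P)$ and $\lambda':=\lambda(Q)$ be the levels given by Lemma \ref{Lem1.sym}.

\emph{Step 1. The level is not small.} Apply Lemma \ref{Lem1.sym} to the group generated by the translation by $2\pi/k_1$, and to the sector of wave numbers $k_0+k_1\Z$. In this sector the number of eigenvalues of $P$ with $\Ree z<\lambda$ is at least the number of unstable eigenvalues of $Q'$. By part 3 of Proposition \ref{Prop2}, $\lambda>\lambda_0$.

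\emph{Step 2. The two levels are incompatible.} Apply Lemma \ref{Lem1.sym} to the group generated by the translation by $2\pi$. It gives
$$
N_\theta(Q,\lambda')=N_\theta(P,\lambda)\quad\text{for all }\theta .
$$
On the other hand, Theorems \ref{Th3} and \ref{Th5} at the level $\lambda$ provide two sectors with
$$
N_{\theta_+}(P,\lambda)>N_{\theta_+}(Q,\lambda),\qquad N_{\theta_-}(P,\lambda)<N_{\theta_-}(Q,\lambda).
$$
Since $N_\theta(Q,\cdot)$ is nondecreasing, the first inequality implies $\lambda'>\lambda$ and the second implies $\lambda'<\lambda$. This contradiction shows that there is no dominated stable bundle, and hence no normally hyperbolic IM. Rescaling gives the theorem with $g_1(y)=-\nu^2L^3P''(Ly)$.
\end{proof}

\begin{remark}
The spectra used in the proof do not depend on the choice of the phase space. So the theorem remains true if $H$ is replaced by any Sobolev space $H^s$, $s\ge0$. Every sufficiently large $L$ gives a force with the stated property.
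\end{remark}

\begin{remark}
An equation without a normally hyperbolic IM may still have a finite-dimensional invariant manifold containing its attractor, see \cite{Rom16} for an example. Whether this happens for the force constructed here is not decided by our argument.
\end{remark}

\begin{thebibliography}{99}
\bibitem{BV92} A. Babin and M. Vishik, \emph{Attractors of Evolution Equations}, North-Holland, Amsterdam, 1992.
\bibitem{Bor19} O. Bordell\`es, Sums of certain fractional parts, arXiv:1901.00170.
\bibitem{BS94} M. Branton and P. Sargos, Points entiers au voisinage d'une courbe plane \`a tr\`es faible courbure, \emph{Bull. Sci. Math.} 118 (1994), 15--28.
\bibitem{Dr61} P. Drazin, Discontinuous velocity profiles for the Orr--Sommerfeld equation, \emph{J. Fluid Mech.} 10 (1961), 571--583.
\bibitem{EKZ13} A. Eden, V. Kalantarov and S. Zelik, Counterexamples to the regularity of Ma\~n\'e projections in the attractors theory, \emph{Russian Math. Surveys} 68 (2013), 199--226.
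\bibitem{FP67} C. Foias and G. Prodi, Sur le comportement global des solutions non-stationnaires des \'equations de Navier--Stokes en dimension 2, \emph{Rend. Sem. Mat. Univ. Padova} 39 (1967), 1--34.
\bibitem{FST88} C. Foias, G. Sell and R. Temam, Inertial manifolds for nonlinear evolutionary equations, \emph{J. Differential Equations} 73 (1988), 309--353.
\bibitem{GG18} C. Gal and Y. Guo, Inertial manifolds for the hyperviscous Navier--Stokes equations, \emph{J. Differential Equations} 265 (2018), 4335--4374.
\bibitem{Guo24} Y. Guo, Inertial manifolds for the two-dimensional hyperviscous Navier--Stokes equations, arXiv:2401.14642.
\bibitem{K18} A. Kostianko, Inertial manifolds for the 3D modified-Leray-$\alpha$ model with periodic boundary conditions, \emph{J. Dynam. Differential Equations} 30 (2018), 1--24.
\bibitem{KSZ} A. Kostianko, C. Sun and S. Zelik, Inertial manifolds for 3D complex Ginzburg--Landau equations with periodic boundary conditions, arXiv preprint, 2021.
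\bibitem{KZ15} A. Kostianko and S. Zelik, Inertial manifolds for the 3D Cahn--Hilliard equations with periodic boundary conditions, \emph{Commun. Pure Appl. Anal.} 14 (2015), 2069--2094.
\bibitem{KZ18} A. Kostianko and S. Zelik, Inertial manifolds for 1D reaction-diffusion-advection systems. Part II: periodic boundary conditions, arXiv:1702.08559.
\bibitem{KZ22} A. Kostianko and S. Zelik, Kwak transform and inertial manifolds revisited, \emph{J. Dynam. Differential Equations} 34 (2022).
\bibitem{Kuk26} I. Kukavica, Inertial manifolds for second-order parabolic equations in one space dimension, arXiv:2611.39185.
\bibitem{Kwak} M. Kwak, Finite-dimensional inertial forms for the 2D Navier--Stokes equations, \emph{Indiana Univ. Math. J.} 41 (1992), 927--981.
\bibitem{Lev} B. Levin, \emph{Lectures on Entire Functions}, Amer. Math. Soc., Providence, 1996.
\bibitem{MPS88} J. Mallet-Paret and G. Sell, Inertial manifolds for reaction diffusion equations in higher space dimensions, \emph{J. Amer. Math. Soc.} 1 (1988), 805--866.
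\bibitem{MPSS93} J. Mallet-Paret, G. Sell and Z. Shao, Obstructions to the existence of normally hyperbolic inertial manifolds, \emph{Indiana Univ. Math. J.} 42 (1993), 1027--1055.
\bibitem{MM82} A. Markus and V. Matsaev, Comparison theorems for spectra of linear operators and spectral asymptotics, \emph{Trudy Moskov. Mat. Obshch.} 45 (1982), 133--181.
\bibitem{PS10} L. Parnovski and A. Sobolev, Bethe--Sommerfeld conjecture for periodic operators with strong perturbations, \emph{Invent. Math.} 181 (2010), 467--540.
\bibitem{Rom00} A. Romanov, Three counterexamples in the theory of inertial manifolds, \emph{Math. Notes} 68 (2000), 378--385.
\bibitem{Rom16} A. Romanov, On the hyperbolicity properties of inertial manifolds of reaction-diffusion equations, arXiv:1602.08953.
\bibitem{RT96} R. Rosa and R. Temam, Inertial manifolds and normal hyperbolicity, \emph{Acta Appl. Math.} 45 (1996), 1--50.
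\bibitem{Shk} A. Shkalikov, Spectral portraits of the Orr--Sommerfeld operator with large Reynolds numbers, arXiv:math-ph/0304030.
\bibitem{Sim} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., Providence, 2005.
\bibitem{TG60} T. Tatsumi and K. Gotoh, The stability of free boundary layers between two uniform streams, \emph{J. Fluid Mech.} 7 (1960), 433--441.
\bibitem{T97} R. Temam, \emph{Infinite-Dimensional Dynamical Systems in Mechanics and Physics}, 2nd ed., Springer, New York, 1997.
\bibitem{Z14} S. Zelik, Inertial manifolds and finite-dimensional reduction for dissipative PDEs, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 144 (2014), 1245--1327.
\bibitem{Z22} S. Zelik, Attractors. Then and now, arXiv:2208.12101.
\end{thebibliography}
\end{document}
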